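# The sharp-interface limit of the Navier–Stokes–Cahn–Hilliard system and the exact range of admissible mobilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of the Navier–Stokes–Cahn–Hilliard system in two and three dimensions converge to the classical two-phase Navier–Stokes flow with surface tension, as long as that flow is smooth, whenever the mobility satisfies $\varepsilon^3\ll m_\varepsilon\ll1$. The fluids may have different densities and viscosities, and the initial data need only converge in $L^2$ and in energy. The condition on the mobility is also necessary, unless the area of the interface is constant in time. For model H with non-vanishing mobility we prove convergence to the Navier–Stokes/Mullins–Sekerka system.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a smooth bounded domain. We study the model of Abels, Garcke and Grün [AGG],

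$$
\begin{gathered}
\partial_t(\varrho(c)v)+\operatorname{div}\big(v\otimes(\varrho(c)v+J)\big)-\operatorname{div}(2\nu(c)Dv)+\nabla P=-\varepsilon\operatorname{div}(\nabla c\otimes\nabla c),\qquad \operatorname{div}v=0,\\
\partial_tc+v\cdot\nabla c=m\Delta\mu,\qquad \mu=-\varepsilon\Delta c+\varepsilon^{-1}W'(c),\qquad J=-\varrho'\,m\nabla\mu,
\end{gathered}\tag{1.1}
$$

with $v=0$ and homogeneous Neumann conditions for $c,\mu$ on $\partial\Omega$. Here $Dv$ is the symmetric gradient and $m=m_\varepsilon>0$ is the mobility. For constant $\varrho$ this is *model H*.

In the sharp-interface problem, a closed hypersurface $\Gamma_t=\partial\Omega_t^+\subset\Omega$ separates two phases $\Omega^\pm_t$. Let $n$ be its normal pointing into $\Omega_t^+$, let $[f]=f^+-f^-$, and let $\sigma=\int_{-1}^1\sqrt{2W}$. The equations are

$$
\begin{gathered}
\varrho_\pm(\partial_tV+V\cdot\nabla V)-\operatorname{div}(2\nu_\pm DV)+\nabla P=0,\quad \operatorname{div}V=0\quad\text{in }\Omega_t^\pm,\qquad V|_{\partial\Omega}=0,\\
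[V]=0,\qquad [2\nu DV-P\,\mathrm{Id}]\,n=\sigma(\operatorname{div}_\Gamma n)\,n,\qquad \text{normal velocity}=V\cdot n+\beta\quad\text{on }\Gamma_t .
\end{gathered}\tag{1.2}
$$

The term $\beta$ depends on a parameter $m_0\ge0$.

- If $m_0=0$, then $\beta=0$. This is the *classical two-phase flow*.
- If $m_0>0$, then $\beta=-\frac{m_0}2[\partial_n\bar\mu]$, where $\bar\mu$ is harmonic off $\Gamma_t$, satisfies the Neumann condition on $\partial\Omega$, and equals $-\frac\sigma2\operatorname{div}_\Gamma n$ on $\Gamma_t$. This is the *Navier–Stokes/Mullins–Sekerka system*. We consider it only for $\varrho_+=\varrho_-$.

### Previous results

Lasarzik [La] developed a relative energy inequality for a non-isothermal version of model H and proposed using such an inequality to pass to the limit $\varepsilon\to0$. That limit was open even at constant temperature. Abels, Fei, Liu and Moser [AFLM] remarked in June 2026 that a convergence result for model H "has remained open for more than two decades". For $m=\varepsilon^\alpha$ the following was known.

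- Formal asymptotics give (1.2) for $\alpha=0,1$ [AGG]. The range $0<\alpha<3$ is expected to give the classical flow; see [DSDB].
- Subsequences converge to varifold solutions for $\alpha=0$ (Abels–Röger [AR]) and for $0\le\alpha<1$ (Abels–Lengeler [AL]). For $\alpha>3$, [AL] gives radial counterexamples with inflow and outflow boundary conditions.
- Abels and Marquardt [AM] proved convergence to a smooth solution for the two-dimensional *Stokes*/Cahn–Hilliard system with $\alpha=0$.
- Abels, Fischer and Moser [AFM] obtained the classical flow, with equal densities and viscosities, as a limit of the Navier–Stokes/*Allen–Cahn* system.
- Weak–strong uniqueness is known for the classical flow [FH] and for the Mullins–Sekerka equation without fluid [FHLS].

### Setting

Let $I\supset[-1,1]$ be an open interval. We assume:

- $W\in C^2(I)\cap C(\bar I)$, $W(\pm1)=0$, and $W(s)\ge c_0(|s|-1)^2$ with $c_0>0$.
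- On $\bar I$, the density $\varrho$ is affine, the viscosity $\nu$ is Lipschitz, and both lie between positive constants. We put $\varrho_\pm=\varrho(\pm1)$ and $\nu_\pm=\nu(\pm1)$.

This covers the quartic potential with equal densities. It also covers the logarithmic potential, normalized to have its minima at $\pm1$, with unequal densities.

Put $e=\frac\varepsilon2|\nabla c|^2+\frac1\varepsilon W(c)$ and $\mathcal D=\varrho(c)\partial_t+(\varrho(c)v+J)\cdot\nabla$. A *weak solution* of (1.1) consists of
$$v\in C_w([0,T];L^2_\sigma)\cap L^2(0,T;H^1_0),\qquad c\in C_w([0,T];H^1)\cap L^2(0,T;H^2),\qquad\mu\in L^2(0,T;H^1).$$
We require that $c\in I$, the equation for $\mu$, and the Neumann condition for $c$ hold almost everywhere, and that

$$
\begin{aligned}
\frac d{dt}\int\varrho(c)v\cdot\varphi&=\int v\cdot\mathcal D\varphi-2\nu(c)Dv:D\varphi+\varepsilon\nabla c\otimes\nabla c:\nabla\varphi,\\
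\frac d{dt}\int c\,\zeta&=\int c(\partial_t\zeta+v\cdot\nabla\zeta)-m\nabla\mu\cdot\nabla\zeta
\end{aligned}\tag{1.3}
$$

for smooth $\zeta$ and smooth solenoidal $\varphi$ compactly supported in $\Omega$. We also require, for all $t$, the energy inequality

$$
E(t):=\int\tfrac12\varrho(c)|v|^2+e\ \le\ \bar E(t):=E(0)-\int_0^t\!\!\int 2\nu(c)|Dv|^2+m|\nabla\mu|^2.\tag{1.4}
$$

For the two potentials above such solutions exist globally; see [ADG] and [AL, §3]. All fluxes in (1.3) lie in $L^1(0,T;L^{3/2})$. By density, (1.3) therefore holds for $\zeta,\varphi\in H^1(0,T;L^2)\cap L^\infty(0,T;W^{1,\infty})$ with $\varphi$ solenoidal and zero on $\partial\Omega$.

A *smooth solution* of (1.2) on $[0,T]$ has a smoothly evolving interface, and fields that are smooth up to the boundary in each phase. See [PS, AW] for local existence. Let $\chi=\pm1$ in $\Omega_t^\pm$, write $\|\cdot\|$ for the $L^2(\Omega)$ norm, and set
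$$
\operatorname{Err}_\varepsilon(t)=\|v-V\|+\|c-\chi\|+\Big|\int e-\sigma|\Gamma_t|\Big| .
$$
The usual optimal-profile data satisfy $\operatorname{Err}_\varepsilon(0)\to0$.

### Results

**Theorem 1.** *Let $(V,\Gamma)$ be a smooth classical two-phase flow on $[0,T]$. There are $C,\gamma>0$ such that, for all $\varepsilon,m>0$, every weak solution of (1.1) with*
$$\delta:=\operatorname{Err}_\varepsilon(0)+m+\varepsilon^3/m\le1$$
*satisfies*
$$\sup_{[0,T]}\operatorname{Err}_\varepsilon+\|\nabla(v-V)\|_{L^2(\Omega\times(0,T))}\le C\delta^\gamma .$$

**Theorem 2.** *Let $(V,\Gamma)$ be as in Theorem 1, and suppose that $t\mapsto|\Gamma_t|$ is not constant. For any sequence of weak solutions with $\varepsilon\to0$ and $\operatorname{Err}_\varepsilon(0)\to0$, the following are equivalent:*

1. *$m_\varepsilon\to0$ and $m_\varepsilon/\varepsilon^3\to\infty$.*
2. *$\sup_{[0,T]}\operatorname{Err}_\varepsilon\to0$.*
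3. *$(v_\varepsilon,c_\varepsilon)\rightharpoonup(V,\chi)$ weakly in $L^2(\Omega\times(0,T))$.*

**Theorem 3.** *Let $\varrho$ be constant, $W(s)=\frac14(1-s^2)^2$, and $m_\varepsilon\to m_0\in(0,\infty)$. Let $(V,\Gamma,\bar\mu)$ be a smooth solution of the Navier–Stokes/Mullins–Sekerka system on $[0,T]$. If $\operatorname{Err}_\varepsilon(0)\to0$, then $\sup_{[0,T]}\operatorname{Err}_\varepsilon\to0$, and $(\nabla v_\varepsilon,\nabla\mu_\varepsilon)\to(\nabla V,\nabla\bar\mu)$ in $L^2(\Omega\times(0,T))$.*

Thus $m=\varepsilon^\alpha$ yields the classical flow exactly for $0<\alpha<3$. We do not optimize $\gamma$, and we do not treat temperature or contact lines.

We use the interfacial relative energy of Fischer, Laux and Simon [FLS]. Apart from the energy itself, we differentiate in time only expressions that are linear in $c$. This avoids errors of size $m/\varepsilon$.

The main obstacle, identified in [AFM] for the Allen–Cahn case, is the stretching of the transition profile by the flow. A direct estimate bounds it only by the square root of the relative energy. Lemma 5 removes this obstacle at the critical scale $\varepsilon^3\|\nabla\mu\|^2$.

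Different viscosities require a correction of $V$. This idea is due to Fischer and Hensel [FH]; Section 4 gives a linear construction suited to diffuse interfaces. Theorem 3 also uses the splitting into good and bad times from [FHLS].

## 2. The relative energy

Throughout, $\varepsilon\le1$ and $\operatorname{Err}_\varepsilon(0)\le1$, so that (1.4) gives uniform bounds. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\Omega,W,\varrho,\nu$ and the smooth solution. We use a parameter $\ell\in(0,\frac13]$, on which the constants do not depend, and write $L=\log(1/\ell)$.

### Geometry

Let $r$ be the signed distance to $\Gamma_t$, positive in $\Omega_t^+$. Choose $r_0$ such that $r$ and the nearest-point projection $\pi$ are smooth on $\{|r|\le3r_0\}\subset\Omega$, and put $n=\nabla r$ there. Fix an even $\eta\in C_c^\infty(-r_0,r_0)$ with $\eta(0)=1$, $\eta''(0)<0$, and $0\le\eta<1$ away from $0$. Define
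$$
\vartheta=\int_0^r\eta,\qquad\xi=\nabla\vartheta,\qquad h=\operatorname{div}\xi,\qquad B=(\beta\circ\pi)(1-\vartheta h)\xi,\qquad U=V+B,\qquad D_t=\partial_t+U\cdot\nabla .
$$
For Theorems 1 and 2, $B=0$. In all cases $U$ is Lipschitz, transports $\Gamma_t$, and has zero divergence on $\Gamma_t$. With the smooth function $a=-\eta(r)(\operatorname{div}_\Gamma U)\circ\pi$ we have

$$
\begin{gathered}
|\vartheta|\asymp|r|,\qquad1-|\xi|^2\asymp r^2,\qquad|\xi\cdot D_t\xi|\lesssim r^2,\\
\big|\nabla|\xi|^2\big|+|\operatorname{div}B|+|D_t\vartheta|+|\nabla D_t\vartheta-a\xi|\lesssim|r| .
\end{gathered}\tag{2.1}
$$

Indeed, $D_tr$ and $D_t\vartheta$ are piecewise smooth and vanish on $\Gamma_t$, and $\xi\cdot D_t\xi=\eta\eta'D_tr$. Both one-sided normal derivatives of $D_t\vartheta$ on $\Gamma_t$ equal $n\cdot\partial_nU=a$.

For solenoidal $\varphi\in H^1_0$, the momentum balance in (1.2) reads

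$$
\int\varrho(\chi)(\partial_tV+V\cdot\nabla V)\cdot\varphi+2\nu(\chi)DV:D\varphi=\frac\sigma2\int\chi\,\varphi\cdot\nabla h.\tag{2.2}
$$

For such $\varphi$ we also have $\int\chi\varphi\cdot\nabla\vartheta=\int\varphi\cdot\nabla|\vartheta|=0$.

Let $j_0=m_0\nabla\bar\mu+\chi B$, with $j_0=0$ if $m_0=0$. By the definition of $\beta$, this field is continuous across $\Gamma_t$, hence Lipschitz. Moreover
$$\partial_t\chi+\operatorname{div}(\chi U)=\chi\operatorname{div}B=\operatorname{div}j_0 .$$
Put
$$u=v-V,\qquad Z=c-\chi,\qquad F=m\nabla\mu+cB-j_0 .$$
Extending these functions by zero and using the no-flux conditions, we obtain

$$
\partial_tZ+\operatorname{div}(ZU)=\operatorname{div}(F-cu)\quad\text{in }\mathbb R^d\times(0,T).\tag{2.3}
$$

### Error functionals

Let $q=\sqrt{2W}$ on $[-1,1]$ and $q=0$ elsewhere. Then $q$ is Lipschitz, and $q(s)\asymp1-|s|$ on $[-1,1]$. Define
$$
\psi(s)=-\frac\sigma2+\int_{-1}^sq,\qquad A=\sqrt\varepsilon\,\nabla c,\qquad b=\frac{q(c)}{\sqrt\varepsilon},\qquad R=A-b\xi,\qquad z=\frac2\sigma\psi(c)-\chi .
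$$
Then $\nabla\psi(c)=bA$ and $\|A\|+\|b\|\lesssim1$. Hence $z$ is bounded in $BV\cap L^\infty$. Also $z\chi\le0$, and

$$
\|Z-z\|\lesssim\big\||c|-1\big\|\lesssim\sqrt\varepsilon.\tag{2.4}
$$

The relative energy density is
$$
\tilde e=e-\xi\cdot\nabla\psi(c)=\tfrac12|R|^2+\tfrac12(1-|\xi|^2)b^2+\varepsilon^{-1}W(c)1_{\{|c|>1\}} .
$$
In particular,

$$
|R|+b|r|+|b-\xi\cdot A|\lesssim\tilde e^{1/2}.\tag{2.5}
$$

Set
$$
\mathcal E=\int\tilde e,\qquad\mathcal B=\int|z||\vartheta|=-\int z\vartheta,\qquad\mathcal R=(\bar E-E)+\|u\|^2+\mathcal E+\mathcal B .
$$
All of these are bounded.

Let $\mathcal O=\{|r|<2r_0\}$. For $f\ge0$ and $y\in\Gamma_t$, write $\bar f(y)=\int_{-2r_0}^{2r_0}f(y+\rho n(y))\,d\rho$. Since $|z|\le2$, we have $\overline{|z|}^{\,2}\lesssim\overline{|z||r|}$. Together with the Sobolev embedding on normal segments, this gives

$$
\int_{\Gamma_t}\overline{|z|}^{\,2}+\int_{\Omega\setminus\mathcal O}|z|\lesssim\mathcal B,\qquad\int|z||\varphi|\lesssim\mathcal B^{1/2}\|\varphi\|_{H^1}.\tag{2.6}
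$$

For $\zeta\in C^1(\bar\Omega)$, integration by parts gives

$$
\int\zeta e-\sigma\int_{\Gamma_t}\zeta=\int\zeta\tilde e-\frac\sigma2\int z\operatorname{div}(\zeta\xi).\tag{2.7}
$$

Taking $\zeta=1$, and using $|z|\lesssim|Z|$ and $\|z\|^2\lesssim\mathcal B^{1/2}$, we find

$$
\mathcal R(0)\lesssim\operatorname{Err}_\varepsilon(0),\qquad\operatorname{Err}_\varepsilon\lesssim(\mathcal R+\varepsilon)^{1/4}.\tag{2.8}
$$

### The capillary stress

Let $\mathcal C(\varphi)=\int(A\otimes A-e\,\mathrm{Id}):\nabla\varphi$. Multiplying the equation for $\mu$ by $\varphi\cdot\nabla c$ gives

$$
\mathcal C(\varphi)=-\int c\operatorname{div}(\mu\varphi)\qquad\text{for }\varphi\in C^1(\bar\Omega)\text{ tangent to }\partial\Omega.\tag{2.9}
$$

**Lemma 4.** *For every Lipschitz field $\varphi$,*
$$
\mathcal C(\varphi)=\int(R\otimes R-\tilde e\,\mathrm{Id}):\nabla\varphi+b\,\xi\cdot(R\cdot\nabla)\varphi+bA\cdot(\varphi\cdot\nabla)\xi+\psi(c)\operatorname{div}(h\varphi).
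$$

*Proof.* Pointwise,
$$A\cdot(A\cdot\nabla)\varphi=R\cdot(R\cdot\nabla)\varphi+b\xi\cdot(R\cdot\nabla)\varphi+\nabla\psi(c)\cdot(\xi\cdot\nabla)\varphi,$$
and $e=\tilde e+\xi\cdot\nabla\psi(c)$. The compactly supported field $(\xi\cdot\nabla)\varphi-\xi\operatorname{div}\varphi-(\varphi\cdot\nabla)\xi$ has divergence $-\operatorname{div}(h\varphi)$. Test this identity with $\psi(c)$. ∎

## 3. The stretching estimate

**Lemma 5.** *For almost every $t$,*
$$
\Big|\int a\,b\,\xi\cdot R\Big|\lesssim L\Psi+\ell,\qquad\text{where }\ \Psi:=\mathcal E+\varepsilon+\varepsilon^{3/2}\|\nabla\mu\|+\varepsilon^3\|\nabla\mu\|^2 .
$$

*Proof.* We test the equation for $\mu$ twice.

**Step 1: the size of $\mu$.** Let $\mu^\flat$ be $\mu$ truncated at $\pm1/\varepsilon$, and let $\mu^\sharp=\mu-\mu^\flat$. Fix $k\in C_c^\infty(I;[0,1])$ with $k=1$ on $[-1,1]$. Put $X=\sqrt\varepsilon\,\|k(c)\mu^\flat\|$. We claim that

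$$
X^2+\int k(c)^2|\mu^\sharp|\lesssim\Psi.\tag{3.1}
$$

The left side equals $\int\mu\zeta$ for $\zeta=\varepsilon k(c)^2\mu^\flat\in H^1\cap L^\infty$. Since $\varepsilon\nabla c=\sqrt\varepsilon R+q(c)\xi$,
$$
\int\mu\zeta=\sqrt\varepsilon\int R\cdot\nabla\zeta+\int\Big(\frac{W'(c)}\varepsilon-\xi\cdot\nabla q(c)\Big)\zeta-\int q(c)h\zeta .
$$
Where $k'(c)\neq0$ we have $b=0$, and hence $\sqrt\varepsilon\nabla c=R$. As $|\varepsilon\mu^\flat|\le1$, the first term is $\lesssim\varepsilon^{3/2}\|R\|\|\nabla\mu\|+\|R\|^2$.

On $\{|c|<1\}$, the bracket equals $\varepsilon^{-1/2}q'(c)(b-\xi\cdot A)$. On $\{|c|\ge1,\ k(c)\ne0\}$, it is $O(\varepsilon^{-1}W(c)^{1/2})$. In both cases it is $O(\varepsilon^{-1/2}\tilde e^{1/2})$, so the second term is $\lesssim\mathcal E^{1/2}X$.

The third term is $\lesssim\varepsilon X$, because $\|q(c)\|\lesssim\sqrt\varepsilon$. Young's inequality now gives (3.1).

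**Step 2: a cancellation.** Define $g$ on $[-1,1]$ by
$$g'=\frac1{q+\ell},\qquad\int_{-1}^1g=0 .$$
Then $|g|\lesssim L$. Put $G=qg$ and $\Phi(s)=\int_{-1}^sg$. Both vanish at $\pm1$. We extend $g,G,\Phi$ by zero, so that $G,\Phi$ are Lipschitz and $|G|+|\Phi|\lesssim Lq$. We have
$$
G(c)=\sqrt\varepsilon\,g(c)(b-\xi\cdot A)+\varepsilon\,\xi\cdot\nabla\Phi(c).
$$
We use this identity against $\mu^\flat$, and the bound $|G|\lesssim Lk^2$ against $\mu^\sharp$:
$$
\Big|\int a\mu G(c)\Big|\lesssim L\int k(c)^2|\mu^\sharp|+L\mathcal E^{1/2}X+\varepsilon\Big|\int\Phi(c)\operatorname{div}(a\mu^\flat\xi)\Big| .
$$
Since $\|\Phi(c)\|\lesssim L\sqrt\varepsilon$, the last term is $\lesssim L\varepsilon^{3/2}\|\nabla\mu\|+L\varepsilon X$. By (3.1),

$$
\Big|\int a\mu G(c)\Big|\lesssim L\Psi.\tag{3.2}
$$

**Step 3: testing with $aG(c)$.** Put $\theta=\ell/(q+\ell)$, so that $qg'=1-\theta$. Below, $q,g,G,\theta$ and their derivatives are evaluated at $c$. On $\{|c|<1\}$ we have $W'=qq'$ and $|A|^2+b^2=2\tilde e+2b\,\xi\cdot A$. Hence
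$$
\begin{aligned}
\varepsilon G'|\nabla c|^2+\varepsilon^{-1}W'G&=qg'|A|^2+q'g\,(|A|^2+b^2)\\
&=(1-\theta)\,A\cdot R+2q'g\,\tilde e+\xi\cdot\nabla(q^2g).
\end{aligned}
$$
Multiply by $a$ and integrate. After integration by parts, the last term contributes $O(L\int q^2)=O(L\varepsilon)$. The remaining term in the weak equation, $\varepsilon\int G\,\nabla a\cdot\nabla c$, is also $O(L\varepsilon)$. Since $A\cdot R=|R|^2+b\,\xi\cdot R$, we get

$$
\int a(1-\theta)\,b\,\xi\cdot R=\int a\mu G(c)+O\big(L(\mathcal E+\varepsilon)\big).\tag{3.3}
$$

**Step 4: the tails.** We have $b^2\le2b\,\xi\cdot A+(b-\xi\cdot A)^2$. Moreover, $\theta^2bA$ is the gradient of $\int_{-1}^c\theta^2q$, and this primitive is bounded by $2\ell$. Integrating by parts gives $\int\theta^2b^2\lesssim\ell+\mathcal E$. Therefore $|\int a\theta b\,\xi\cdot R|\lesssim\ell+\mathcal E$. Together with (3.2) and (3.3), this proves the lemma. ∎

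## 4. Correcting for different viscosities

If $\nu_+\neq\nu_-$, then $V$ has a kink on $\Gamma_t$. We add a field $w$ that moves the kink to the diffuse interface. Put
$$\Sigma=2\nu(c)Dv-2\nu(\chi)DV,\qquad\Xi=L(\mathcal R+\ell).$$

**Proposition 6.** *Let $\varepsilon\le\ell^5$. There is a solenoidal field $w$, admissible in (1.3), such that with $\tilde u=u-w$ and a constant $c_1>0$:*

- **(a)** $\|w\|^2\lesssim\mathcal B+\varepsilon$, $\ \|\nabla w\|\lesssim\|Z\|$ and $\|\nabla w\|_{L^\infty}\lesssim L$.
- **(b)** $\|D_tw\|\lesssim(\mathcal B+\varepsilon)^{1/2}+\|u\|+\|F\|$.
- **(c)** $\int|Z|(|u|+|w|)+|u||\nabla w|\lesssim\mathcal B^{1/2}\|\nabla\tilde u\|+\Xi$.
- **(d)** $\big|\mathcal C(w)-\frac\sigma2\int\chi w\cdot\nabla h\big|\lesssim\Xi$.
- **(e)** $\int\Sigma:D\tilde u\ge2c_1\|\nabla\tilde u\|^2-C\Xi$.

*Part (a) holds for all $t$, and the others hold for almost all $t$.*

*Proof.* **Step 1: potential estimates.** Define
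$$
k_\ell(x)=(|x|+\ell)^{1-d},\qquad f=(|z|+b\tilde e^{1/2})1_{\mathcal O},\qquad\Pi=\min(k_\ell*f,L)+\mathcal B+\ell .
$$
We claim that

$$
\big\|k_\ell*|Z|\big\|^2\lesssim\mathcal B+\varepsilon,\qquad\int_\Omega\Pi^2+f\Pi\lesssim\Xi.\tag{4.1}
$$

We use three elementary facts:

- On $\mathcal O$ we have $|x-x'|\gtrsim|\pi x-\pi x'|$.
- For $y\in\Gamma_t$ we have $\int_{\Gamma_t}k_\ell(y-y')\,dy'\lesssim L$.
- We have $\int_\Omega k_\ell(x-x')k_\ell(x-x'')\,dx\lesssim|x'-x''|^{3/2-d}$, and this kernel is integrable on $\Gamma_t$.

By these facts and Schur's test, every $g\ge0$ supported in $\mathcal O$ satisfies

$$
\int g\,(k_\ell*g)\lesssim L\|\bar g\|_{L^2(\Gamma_t)}^2,\qquad\|k_\ell*g\|\lesssim\|\bar g\|_{L^2(\Gamma_t)},\qquad\sup_{\mathcal O}k_\ell*g\lesssim L\|\bar g\|_{L^\infty(\Gamma_t)}.\tag{4.2}
$$

For the first claim in (4.1), apply (4.2) to $|z|1_{\mathcal O}$ and Young's convolution inequality to the remainder, and use (2.4) and (2.6).

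For the second claim, note that $b^2\le2\partial_n\psi(c)+C\tilde e$ in $\mathcal O$. Thus $\overline{b^2}\lesssim1+\bar{\tilde e}$, and so $\bar f\lesssim\overline{|z|}+\bar{\tilde e}^{\,1/2}+\bar{\tilde e}$. It follows that $\min(\bar f,\bar f^2)\lesssim\overline{|z|}^{\,2}+\bar{\tilde e}$.

Split $f=f_1+f_2$, where $f_1$ is the restriction of $f$ to the normal segments on which $\bar f\le1$. Then $\|\bar f_1\|_{L^2}^2+\|f_2\|_{L^1}\lesssim\mathcal E+\mathcal B$. By (4.2) and the symmetry of $k_\ell$,
$$
\begin{aligned}
\int f\min(k_\ell*f,L)&\le L\int f_2+\int(f_1+f_2)(k_\ell*f_1)\lesssim L(\mathcal E+\mathcal B),\\
\int\min(k_\ell*f,L)^2&\le2\|k_\ell*f_1\|^2+2L\|k_\ell*f_2\|_{L^1(\Omega)}\lesssim L(\mathcal E+\mathcal B).
\end{aligned}
$$
Since $\int f\lesssim1$, this proves (4.1).

**Step 2: a Newtonian potential.** Let $N_\ell$ be the fundamental solution of $\Delta$, mollified at scale $\ell$, and put $p=N_\ell*Z$. On bounded sets,
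$$|N_\ell|+|\nabla N_\ell|\lesssim k_\ell,\qquad|\nabla^2N_\ell|\lesssim(|x|+\ell)^{-d}.$$
Convolution with $\nabla^2N_\ell$ is bounded on $L^2$, uniformly in $\ell$. The function $\Delta p$ is the mollification of $Z$, so (2.4) and the $BV\cap L^\infty$ bound on $z$ give

$$
\|\Delta p-z\|^2\lesssim\ell.\tag{4.3}
$$

We claim that on $\{|r|<r_0\}$,

$$
|\nabla^2p|\lesssim L,\qquad|p|+|\nabla p|+|\nabla^2p-\Delta p\;n\otimes n|\lesssim\Pi.\tag{4.4}
$$

The contribution of $Z-z$ to each of these quantities is $O(\ell^{-d/2}\sqrt\varepsilon)=O(\ell)$. We may therefore replace $Z$ by $z$. Since $|z|\le2$, all the quantities are then $O(L)$. On $\{|r|<r_0\}$ we have $k_\ell*|z|\lesssim k_\ell*f+\mathcal B$, which bounds $p$ and $\nabla p$.

Now let $\tau$ be a smooth field supported in $\mathcal O$ with $\tau\cdot n=0$. Then
$$\operatorname{div}(z\tau)=z\operatorname{div}\tau+\tfrac2\sigma\,bR\cdot\tau=O(f).$$
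Consequently
$$
(\nabla^2N_\ell*z)(x)\,\tau(x)=\int\nabla^2N_\ell(x-y)\big(\tau(x)-\tau(y)\big)z(y)\,dy+\big(\nabla N_\ell*\operatorname{div}(z\tau)\big)(x)
$$
is $O(k_\ell*f+\mathcal B)$. Take for $\tau$ the columns of $\mathsf P=\mathrm{Id}-n\otimes n$, multiplied by a cutoff. This gives $|\nabla^2p\,\mathsf P|\lesssim\Pi$, and (4.4) follows because $\nabla^2p$ is symmetric.

**Step 3: definition of $w$.** On $\Gamma_t$, put
$$a_0=n\cdot DVn,\qquad M=\mathsf P\,DV\,\mathsf P-a_0\mathsf P,\qquad s=\nu_\pm\mathsf P\,DV^\pm n .$$
These have the same value from both sides, by $[V]=0$, $\operatorname{div}V=0$ and the tangential stress balance. Extend them constantly along normals and multiply by $\eta(r)$. Then $Mn=0$, $s\cdot n=0$, and

$$
DV=a_0\mathrm{Id}+M+\nu(\chi)^{-1}(s\otimes n+n\otimes s)+O(|r|).\tag{4.5}
$$

Let $\nu_*=\nu_+^{-1}-\nu_-^{-1}$, and define, with summation over repeated indices,
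$$
w_i=\nu_*\,\partial_j\big(p\,(s_in_j-n_is_j)\big).
$$
This field is supported in $\{|r|<r_0\}$, and it is solenoidal by antisymmetry. By (4.4),

$$
|w|\lesssim\Pi,\qquad\partial_kw_i=\nu_*\,\Delta p\;s_in_k+O(\Pi),\qquad|\xi\cdot\partial_kw|\lesssim\Pi.\tag{4.6}
$$

**Step 4: verification.** Part (a) follows from (4.1), (4.4) and the $L^2$ bound for $\nabla^2N_\ell$.

For (b), let $\mathcal K$ be $N_\ell$ or one of its first derivatives. By (2.3),
$$
D_t(\mathcal K*Z)(x)=\int\big(U(x)-U(y)\big)\cdot\nabla\mathcal K(x-y)Z(y)\,dy+\big(\partial_j\mathcal K*(F-cu)_j\big)(x).
$$
The first term is $O(k_\ell*|Z|)$. In the second, write $c=\frac2\sigma\psi(c)+(Z-z)$. Its $L^2$ norm is then
$$\lesssim\|F\|+\|u\|+\ell^{-d/2}\|(Z-z)u\|_{L^1}\lesssim\|F\|+\|u\|.$$
This proves (b), and it shows that $w$ is admissible.

For (c), note that $\int|z|(|u|+|w|)\lesssim\int|z||\tilde u|+\int f\Pi$ and $|\nabla w|\lesssim|z|+|\Delta p-z|+\Pi$. Now use (2.4), (2.6), (4.1) and (4.3).

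For (d), Lemma 4 shows that the expression equals
$$
\int R\otimes R:\nabla w+b\,\xi\cdot(R\cdot\nabla)w+bR\cdot(w\cdot\nabla)\xi+\tfrac12b^2\,w\cdot\nabla|\xi|^2+\tfrac\sigma2z\,w\cdot\nabla h .
$$
By (2.1), (2.5) and (4.6), this is $O(L\mathcal E+\int f\Pi)=O(\Xi)$.

For (e), observe that every Lipschitz function $\phi$ satisfies
$$\phi(c)-\phi(\chi)=\tfrac12\big(\phi(1)-\phi(-1)\big)z+O\big(\big||c|-1\big|\big).$$
Apply this to $\nu$ and $1/\nu$, and insert (4.5) and (4.6) into
$$\Sigma=2\nu(c)D\tilde u+2\nu(c)Dw+2(\nu(c)-\nu(\chi))DV .$$
The coefficients of $s\otimes n+n\otimes s$ cancel to leading order, leaving
$$
\Sigma=2\nu(c)D\tilde u+(\nu_+-\nu_-)\Delta p\,(a_0\mathrm{Id}+M)+O\big(\Pi+|\Delta p-z|+\big||c|-1\big|+|r||z|\big).
$$
The remainder has squared $L^2$ norm $O(\Xi)$, and $\mathrm{Id}:D\tilde u=0$. Two integrations by parts give
$$
\int\Delta p\,M_{ij}\partial_j\tilde u_i=\int M_{ij}\,\partial_j\partial_kp\,\partial_k\tilde u_i+O\Big(\int|\nabla M||\nabla p||\nabla\tilde u|\Big).
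$$
This is $O(\|\Pi\|\|\nabla\tilde u\|)$ by (4.4) and $Mn=0$. Korn's and Young's inequalities now yield (e). ∎

## 5. The relative energy inequality and Theorem 1

For a constant $K$ fixed below, put $\lambda=K\vartheta-\frac\sigma2h$, and define
$$
\mathcal L(\zeta)=-m\int\nabla\mu\cdot\nabla\zeta-\int c\operatorname{div}(\zeta B),\qquad Q=\mathcal L(\mu-\lambda).
$$

**Proposition 7.** *Let $\varepsilon\le\ell^5$. There is an absolutely continuous function $Y$, depending on $\ell$, such that $Y\asymp\mathcal R+\sqrt\varepsilon$ on $[0,T]$ and, almost everywhere,*
$$
Y'+c_1\|\nabla\tilde u\|^2\le Q+C\|F\|\|u\|+CL\big(\mathcal R+\ell+\|J\|+\varepsilon^{3/2}\|\nabla\mu\|+\varepsilon^3\|\nabla\mu\|^2\big).
$$

*Proof.* Write $\varrho=\varrho(c)$ and define
$$
Y=\bar E-\int\varrho v\cdot V+\frac12\int\varrho|V|^2-\int\varrho u\cdot w-\int\lambda c+K\int\chi\vartheta+K'\sqrt\varepsilon .
$$
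By (2.4),
$$
Y=(\bar E-E)+\int\varrho\big(\tfrac12|u|^2-u\cdot w\big)+\mathcal E+K\mathcal B+\big(K'+O(1+K)\big)\sqrt\varepsilon .
$$
By Proposition 6(a), we can fix first $K$ and then $K'$, independently of $\ell$, so that $Y\asymp\mathcal R+\sqrt\varepsilon$.

Since $\varrho$ is affine, (1.3) gives $\frac d{dt}\int\varrho\zeta=\int\mathcal D\zeta$. Put
$$
\mathcal N=\mathcal DV-\varrho(\chi)(\partial_tV+V\cdot\nabla V),\qquad\text{so that}\quad|\mathcal N|\lesssim|Z|+|u|+|J| .
$$
Then (2.2) becomes
$$\int\varphi\cdot\mathcal DV=\int\varphi\cdot\mathcal N-2\nu(\chi)DV:D\varphi-\chi\varphi\cdot\nabla\lambda .$$
We use this identity with $\varphi=u,w$, and we use (1.3) with $\varphi=V,w$ and $\zeta=\frac12|V|^2,\ V\cdot w,\ \lambda$. The result is
$$
\begin{aligned}
\frac d{dt}\Big(\bar E-\int\varrho v\cdot V+\frac12\int\varrho|V|^2\Big)&=-m\|\nabla\mu\|^2-\mathcal C(V)-\int\big(\Sigma:Du+u\cdot\mathcal N-\chi u\cdot\nabla\lambda\big),\\
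\frac d{dt}\int\varrho u\cdot w&=\mathcal C(w)+\int u\cdot\mathcal Dw-\int\big(\Sigma:Dw+w\cdot\mathcal N-\chi w\cdot\nabla\lambda\big),\\
\frac d{dt}\int\lambda c&=\int c(\partial_t\lambda+V\cdot\nabla\lambda)+cu\cdot\nabla\lambda-m\nabla\mu\cdot\nabla\lambda .
\end{aligned}
$$
Also $\frac d{dt}\int\chi\vartheta=\int\chi(\partial_t\vartheta+\operatorname{div}(\vartheta U))$. Write $V\cdot\nabla\lambda=\operatorname{div}(\lambda U)-\operatorname{div}(\lambda B)$. By (2.9), $\mathcal C(V)=\mathcal C(U)+\int c\operatorname{div}(\mu B)$. Adding up, we obtain
$$
Y'+\int\Sigma:D\tilde u=Q+T_1-T_2-T_3,
$$
where
$$
\begin{aligned}
T_1&=\frac\sigma2\int c\big(\partial_th+\operatorname{div}(hU)\big)-\mathcal C(U),\\
T_2&=K\int Z(D_t\vartheta+\vartheta\operatorname{div}B)+\int Zu\cdot\nabla\lambda+\int\tilde u\cdot\mathcal N,\\
T_3&=\mathcal C(w)-\frac\sigma2\int\chi w\cdot\nabla h+\int u\cdot\mathcal Dw .
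\end{aligned}
$$

In $T_1$, replace $\frac\sigma2c$ by $\psi(c)$ at a cost $O(\sqrt\varepsilon)$. Then use $\int\psi(c)\partial_th=-\int bA\cdot\partial_t\xi$ and Lemma 4:
$$
\begin{aligned}
T_1&=-\int bA\cdot D_t\xi-\int b\,\xi\cdot(R\cdot\nabla)U+O(\mathcal E+\sqrt\varepsilon)\\
&=-\int bR\cdot\nabla D_t\vartheta-\int b^2\,\xi\cdot D_t\xi+O(\mathcal E+\sqrt\varepsilon)\\
&=-\int a\,b\,\xi\cdot R+O(\mathcal E+\sqrt\varepsilon).
\end{aligned}
$$
The last step uses (2.1) and (2.5). Lemma 5 bounds the remaining integral.

By (2.1) and Proposition 6(a), (c),
$$|T_2|\lesssim\mathcal B^{1/2}\|\nabla\tilde u\|+\Xi+\|J\| .$$
Finally, $\mathcal Dw=\varrho D_tw+\big((\varrho u-\varrho B+J)\cdot\nabla\big)w$. Hence Proposition 6(a)–(d) gives
$$|T_3|\lesssim\mathcal B^{1/2}\|\nabla\tilde u\|+\Xi+\|F\|\|u\|+L\|J\| .$$
Proposition 6(e) and Young's inequality complete the proof. ∎

**Proof of Theorem 1.** By (1.4), we may assume that $\delta$ is small. Here $B=0$ and $F=m\nabla\mu$, so
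$$Q+C\|F\|\|u\|\le Cm\|\nabla\mu\|,\qquad\|J\|\lesssim m\|\nabla\mu\|.$$
Let $\ell\ge\delta^{1/8}$. Then $\varepsilon\le\delta^{2/3}\le\ell^5$, and Proposition 7 gives
$$
Y'+c_1\|\nabla\tilde u\|^2\le C_*L\,(Y+\ell+\mathsf s),\qquad\mathsf s:=(m+\varepsilon^{3/2})\|\nabla\mu\|+\varepsilon^3\|\nabla\mu\|^2 .
$$
Since $m\int_0^T\|\nabla\mu\|^2\lesssim1$, we have $\int_0^T\mathsf s\lesssim\delta^{1/2}\le\ell$.

Set $\tau=1/(4C_*)$, and suppose that $\mathcal R(t_0)\le\ell$. For $t\in[t_0,t_0+\tau]\cap[0,T]$, Gronwall's lemma gives

$$
\mathcal R(t)+\int_{t_0}^t\|\nabla\tilde u\|^2\le CL\ell\,e^{C_*L\tau}=CL\ell^{3/4}\le\ell^{1/2},\tag{5.1}
$$

provided $\ell$ is below a fixed constant.

By (2.8), $\mathcal R(0)\le\delta^{1/8}$. Apply (5.1) successively with $t_0=i\tau$ and $\ell=\delta^{2^{-i}/8}$, for $0\le i<T/\tau$. The number of steps does not depend on $\delta$. The theorem follows from (2.8) and $\|\nabla u\|\lesssim\|\nabla\tilde u\|+\|Z\|$. ∎

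## 6. Proof of Theorem 2

Theorem 1 gives (1)⇒(2), and (2)⇒(3) is clear. Assume (3). Since $|c_\varepsilon|\to1$ in $L^2$, the convergence $c_\varepsilon\to\chi$ is strong. Together with (1.4), this gives the weak $L^2$ convergences
$$\sqrt{\varrho(c_\varepsilon)}\,v_\varepsilon\rightharpoonup\sqrt{\varrho(\chi)}\,V,\qquad\sqrt{\nu(c_\varepsilon)}\,Dv_\varepsilon\rightharpoonup\sqrt{\nu(\chi)}\,DV .$$
By (2.7), $\int e-\mathcal E\to\sigma|\Gamma_t|$ in $L^1(0,T)$.

Integrate (1.4) over $t\in(0,T)$ and compare it with the energy equality of the smooth solution. The initial energies converge, so weak lower semicontinuity yields

$$
\int_0^T\mathcal E\,dt+m_\varepsilon\int_0^T(T-t)\|\nabla\mu\|^2\,dt\to0.\tag{6.1}
$$

If (1) fails, then along a subsequence either $m_\varepsilon\gtrsim1$ or $m_\varepsilon\lesssim\varepsilon^3$. We may also assume that $\mathcal E(t)+\|Z(t)\|\to0$ for $t=0$ and for almost every $t$. In each case we show that $|\Gamma_t|$ is constant, which is a contradiction.

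**Case $m_\varepsilon\gtrsim1$.** By (6.1), along a further subsequence $\|\nabla\mu(t)\|\to0$ for almost every $t$. Let $\varphi\in C_c^\infty(\Omega)$ be solenoidal. Then (2.9) gives $\mathcal C(\varphi)\to0$, whereas Lemma 4, (2.1) and (2.5) give $\mathcal C(\varphi)\to\frac\sigma2\int\chi\varphi\cdot\nabla h$. So this integral vanishes, and by density it also vanishes for $\varphi=V(t)$. Hence
$$\frac d{dt}|\Gamma_t|=\int_{\Gamma_t}h\,V\cdot n=-\frac12\int\chi V\cdot\nabla h=0 .$$

**Case $m_\varepsilon\lesssim\varepsilon^3$.** Choose $G\in C_c^\infty(-1,1)$ with $\int_{-1}^1G/q=1$, and put $\hat G(s)=\int_{-1}^sG/q$. Then
$$\varepsilon^{-1}G(c)=\xi\cdot\nabla\hat G(c)+(G/q^2)(c)\,b\,(b-\xi\cdot A).$$
Thus, for $t=0$ and almost every $t$,
$$
\frac1\varepsilon\int G(c(t))=-\int h\,\hat G(c(t))+O(\mathcal E^{1/2})\to|\Gamma_t| .
$$
On the other hand, $\partial_tc\in L^2(0,T;(H^1)')$, so we may test the Cahn–Hilliard equation with $G'(c)$. The transport term vanishes. Since $\|\nabla c\|\lesssim\varepsilon^{-1/2}$, for $t<T$ we obtain
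$$
\frac1\varepsilon\Big|\int G(c(t))-G(c(0))\Big|\lesssim\frac{m_\varepsilon}{\varepsilon^{3/2}}\int_0^t\|\nabla\mu\|\lesssim\Big(\frac{m_\varepsilon}{\varepsilon^3}\Big)^{1/2}\Big(m_\varepsilon\int_0^t\|\nabla\mu\|^2\Big)^{1/2}.
$$
This tends to zero by (6.1). Hence $|\Gamma_t|=|\Gamma_0|$. ∎

## 7. Proof of Theorem 3

Now $J=0$, $m\asymp1$, and $W$ is the quartic potential. It remains to estimate $Q$.

### Compactness

The functions $\psi(c_\varepsilon(t))$ are bounded in $BV$. The mean of $c_\varepsilon$ is conserved and tends to a number in $(-1,1)$. For small $\varepsilon$, the functions $c_\varepsilon(t)$ therefore lie close to an $L^1$-compact set of non-constant functions. Hence one of finitely many fixed fields $\varphi\in C_c^\infty(\Omega)$ satisfies $\int c_\varepsilon(t)\operatorname{div}\varphi\ge1$. Then (2.9) bounds the mean of $\mu$, as in [Ch, Lemma 3.4], and we get

$$
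\|\mu\|_{H^1}\lesssim1+\|\nabla\mu\|\lesssim1+\|F\|.\tag{7.1}
$$

By (1.3), the maps $t\mapsto\int c_\varepsilon\zeta$ are equicontinuous for smooth $\zeta$. It suffices to prove the theorem along a subsequence of an arbitrary sequence. So we may assume that $c_\varepsilon(t)\to c_*(t)$ in $L^2$ for every $t$, and that $(v_\varepsilon,\mu_\varepsilon)\rightharpoonup(v_*,\mu_*)$ in $L^2(0,T;H^1)$. Here $|c_*|=1$, $c_*\in C([0,T];L^2)$, and

$$
\frac d{dt}\int c_*\zeta=\int(c_*v_*-m_0\nabla\mu_*)\cdot\nabla\zeta\qquad\text{for }\zeta\in C^\infty(\bar\Omega).\tag{7.2}
$$

### Graph times

Fix a small $h_0>0$ and $\eta_0\in C_c^\infty(-r_0,r_0)$ with $\eta_0=1$ on $[-h_0,h_0]$ and $h_0|\eta_0'|\le\frac12$. Call $t$ a *graph time* if there is a Lipschitz function $H:\Gamma_t\to[-h_0,h_0]$ with $|\nabla H|\le1$ such that
$$
c_*(t)=\chi(t)\circ\Theta,\qquad\Theta(x)=x-\eta_0(r)H(\pi x)\,n .
$$
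This says that the interface of $c_*(t)$ is the normal graph of $H$. By the Arzelà–Ascoli theorem, the set $\mathcal G$ of graph times is closed, and $\Theta$ depends continuously on $t\in\mathcal G$ in the uniform norm.

The next lemma uses four known results. The first two concern solutions of $\mu=-\varepsilon\Delta c+\varepsilon^{-1}W'(c)$ with Neumann condition and bounded energy, as $\varepsilon\to0$.

- **Chen** [Ch, Theorem 3.6]. If $\|\mu\|$ is bounded, then $\int\big(\frac\varepsilon2|\nabla c|^2-\frac1\varepsilon W(c)\big)_+\to0$.
- **Tonegawa** [To]. Suppose that $c$ is bounded in $L^\infty$ and $\mu$ is bounded in $W^{1,p}$, with $p>d/2$. Then, inside $\Omega$, any limit of $\sigma^{-1}e\,dx$ is the weight of an integral $(d-1)$-varifold whose first variation is the limit of $-\sigma^{-1}\mathcal C$.
- **Meyers–Ziemer** [MZ]. If a measure $\omega$ satisfies $\omega(B_\rho(y))\le C\rho^{d-1}$ for all balls, then $W^{1,1}(\mathbb R^d)$ has a bounded trace in $L^1(\omega)$.
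- **Allard** [Al]. Consider an integral $(d-1)$-varifold in a ball centred on its support. Suppose its mass ratio is sufficiently close to one, and the scaled $L^p$ norm of its mean curvature is sufficiently small, with $p>d-1$. Then in a smaller concentric ball its support is a $C^{1,1-(d-1)/p}$ graph, with uniform bounds.

**Lemma 8.** *For each $\Lambda$ there is $\kappa>0$ with the following property for almost every $t$. If $\|\mu_\varepsilon(t)\|_{H^1}\le\Lambda$ and $\mathcal R_\varepsilon(t)\le\kappa$ along some subsequence, then $t\in\mathcal G$.*

*Proof.* Constants in this proof may depend on $\Lambda$. By the maximum principle, $|c|\le1+\phi$, where $\phi$ solves $-\varepsilon^2\Delta\phi+\phi=\varepsilon|\mu|$ with Neumann condition. Elliptic estimates give $\|\phi\|_{L^\infty}\lesssim\varepsilon^{1-d/6}\|\mu\|_{L^6}$. So $c$ is bounded, and Tonegawa's theorem applies.

Along a further subsequence, $e\,dx\rightharpoonup\omega$ and $(e\,\mathrm{Id}-A\otimes A)\,dx\rightharpoonup S\omega$ as measures on $\bar\Omega$, and $\mu_\varepsilon(t)\rightharpoonup\hat\mu$ in $H^1$. We have $\frac\sigma2|\nabla c_*|\le\omega$. Chen's theorem gives $0\le S\le\mathrm{Id}$ and $\operatorname{tr}S\ge d-1$. By (2.9),

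$$
\int S:\nabla\varphi\,d\omega=\int c_*\operatorname{div}(\hat\mu\varphi)\qquad\text{for }\varphi\in C^1(\bar\Omega)\text{ tangent to }\partial\Omega.\tag{7.3}
$$

*Density bounds.* Let $\gamma_0$ be smooth and non-increasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $\mathsf M(\rho)=\int\gamma_0(|x-y|/\rho)\,d\omega$. We test (7.3) with $\gamma_0(|x-y|/\rho)X_y(x)$ in two cases.

- If $y\in\Omega$ and $\rho<\operatorname{dist}(y,\partial\Omega)$, take $X_y=x-y$.
- If $y\in\partial\Omega$ and $\rho$ is small, take $X_y=x-y-\big((x-y)\cdot\nabla d_\Omega-d_\Omega\big)\nabla d_\Omega$, where $d_\Omega=\operatorname{dist}(\cdot,\partial\Omega)$. This field is tangent to $\partial\Omega$, and $\nabla X_y=\mathrm{Id}+O(|x-y|)$.

Since $\int_{B_\rho(y)\cap\Omega}|\hat\mu|+\rho|\nabla\hat\mu|\lesssim\rho^{d-1/2}$, in both cases
$$(1+C\rho)\rho\,\mathsf M'\ge(d-1-C\rho)\mathsf M-C\rho^{d-1/2}.$$
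Hence $\exp(C\rho)\rho^{1-d}\mathsf M(\rho)+C'\rho^{1/2}$ is non-decreasing for suitable $C,C'$.

By integrality, $\omega$ has density at least $\sigma$ at $\omega$-almost every point of $\Omega$. Apply the monotonicity at such a point up to its distance from $\partial\Omega$, and at the nearest boundary point for larger radii. This gives $\omega(B_\rho(y))\gtrsim\rho^{d-1}$ for all $y\in\Omega\cap\operatorname{supp}\omega$ and all $\rho$ below a fixed constant. The monotonicity also gives $\omega(B_\rho(y))\lesssim\rho^{d-1}$ for $y\in\mathcal O$.

*Regularity.* By (2.6) and (2.7),
$$\Big|\int\zeta\,d\omega-\sigma\int_{\Gamma_t}\zeta\Big|\lesssim\kappa^{1/2}\|\zeta\|_{C^1}.$$
With the lower density bound, this shows that the Hausdorff distance between $\Omega\cap\operatorname{supp}\omega$ and $\Gamma_t$ tends to zero as $\kappa\to0$, uniformly in $t$.

The trace theorem applied to $\hat\mu^4\in W^{1,1}$ bounds $\hat\mu$ in $L^4(\omega|_\Omega)$. By (7.3) and $|\nabla c_*|\lesssim\omega$, the mean curvature is bounded in $L^4$ as well. Since $4>d-1$, Allard's theorem applies on balls of a fixed small radius once $\kappa$ is small. Thus $\Omega\cap\operatorname{supp}\omega$ is a normal graph over $\Gamma_t$, whose $C^1$ norm tends to zero with $\kappa$.

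The function $c_*(t)$ is locally constant off this graph, and $\|c_*(t)-\chi(t)\|_{L^1}\lesssim\kappa^{1/2}$. Hence $t\in\mathcal G$ for small $\kappa$. ∎

### The estimate for $Q$

**Lemma 9.** *There are functions $o_\varepsilon\rightharpoonup0$ in $L^2(0,T)$ such that*
$$Q\le-\frac1{4m}\|F\|^2+C\mathcal R+o_\varepsilon .$$

*Proof.* Since $\operatorname{div}j_0=\chi\operatorname{div}B$ and $j_0$ is tangent to $\partial\Omega$,

$$
\mathcal L(\zeta)=-\int F\cdot\nabla\zeta-\int Z\zeta\operatorname{div}B.\tag{7.4}
$$

*Times outside $\mathcal G$.* We have $\|m\nabla(\mu-\lambda)-F\|\lesssim1$. So (7.1) and (7.4) give $Q\le-\frac1{2m}\|F\|^2+C_1$. By (7.1), there is $\Lambda$ such that $\|F\|^2\le4mC_1$ implies $\|\mu\|_{H^1}\le\Lambda$. Take $\kappa$ from Lemma 8 and set
$$o_\varepsilon=\Big(Q+\frac1{4m}\|F\|^2-\frac{C_1}\kappa\mathcal R\Big)_+\in[0,C_1].$$
If $o_\varepsilon(t)>0$, then $\|\mu\|_{H^1}\le\Lambda$ and $\mathcal R\le\kappa$. By Lemma 8, $o_\varepsilon(t)\to0$ for almost every $t\notin\mathcal G$.

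*Times in $\mathcal G$.* Put $\phi=\lambda+(\bar\mu-\lambda)\circ\Theta$. This function is uniformly Lipschitz and independent of $\varepsilon$. Since $\lambda=\bar\mu$ on $\Gamma_t$, the difference $\phi-\lambda$ vanishes on the interface of $c_*(t)$. We split
$$Q=\mathcal L(\mu-\phi)+\mathcal L(\phi-\lambda).$$

Because $j_0$ is Lipschitz,
$$m_0\nabla\phi+c_*B=j_0\circ\Theta+O(|H|+|\nabla H|)=j_0+O(|H|+|\nabla H|)$$
in $\mathcal O$, and there is no error outside $\mathcal O$. Hence
$$
\|m\nabla(\mu-\phi)-F\|\lesssim\rho_\varepsilon:=\|H\|_{H^1(\Gamma_t)}+\|c_\varepsilon-c_*\|+|m-m_0| .
$$
By (2.1), $\|Z\operatorname{div}B\|^2+\|Z\operatorname{div}B\|_{L^1}\lesssim\mathcal B+\sqrt\varepsilon$. In the last term of (7.4), split $\mu-\phi$ into its mean, which is $O(1+\|F\|)$, and its mean-free part. Poincaré's and Young's inequalities give
$$
\mathcal L(\mu-\phi)\le-\frac1{2m}\|F\|^2+C(\rho_\varepsilon^2+\mathcal B+\sqrt\varepsilon).
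$$
Let $n_H$ be the normal of the graph of $H$. Lower semicontinuity of the total variation gives
$$
\liminf_{\varepsilon\to0}\mathcal E(t)\ge\sigma\int_{\operatorname{graph}H}(1-\xi\cdot n_H)\gtrsim\|H\|^2_{H^1(\Gamma_t)} .
$$
So for a suitable $C$, the function $(\rho_\varepsilon^2-C\mathcal E)_+$ tends to zero pointwise and boundedly on $\mathcal G$.

It remains to treat $\mathcal L(\phi-\lambda)$. It converges weakly in $L^2(\mathcal G)$ to
$$-m_0\int\nabla\mu_*\cdot\nabla(\phi-\lambda)-\int c_*\operatorname{div}\big((\phi-\lambda)B\big).$$
The second integral is zero, since $\phi-\lambda$ vanishes on the interface of $c_*(t)$.

To treat the first integral, fix a countable family of nonnegative $\zeta\in C^\infty(\bar\Omega)$. Choose it so that, for every relatively open subset of $\bar\Omega$, the members supported in that set span an $H^1$-dense subspace of the Lipschitz functions vanishing outside it. For almost every $t$, (7.2) holds pointwise for the whole family.

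If $c_*(t)$ is constant on $\operatorname{supp}\zeta$, then $t$ is an extremum of $t'\mapsto\int c_*(t')\zeta$, because $|c_*|=1$. Moreover, $\int c_*v_*\cdot\nabla\zeta=0$ at time $t$. So (7.2) gives $\int\nabla\mu_*\cdot\nabla\zeta=0$. By density, $\int\nabla\mu_*\cdot\nabla(\phi-\lambda)=0$ for almost every $t\in\mathcal G$. ∎

### Conclusion

Fix $\ell$. For small $\varepsilon$, Proposition 7 and Lemma 9 give
$$
Y'+c_2\big(\|\nabla\tilde u\|^2+\|F\|^2\big)\le C_*L\,(Y+\ell)+o_\varepsilon+o'_\varepsilon ,
$$
where $o_\varepsilon'\to0$ in $L^1(0,T)$, and $c_2,C_*>0$ do not depend on $\ell$. The integrals $\int_{t_0}^t\exp(C_*L(t-t'))\,(o_\varepsilon+o_\varepsilon')(t')\,dt'$ tend to zero uniformly in $t$.

Let $\tau=1/(4C_*)$, let $t_1=\min(t_0+\tau,T)$, and suppose that $\mathcal R(t_0)\to0$. Gronwall's lemma yields
$$
\limsup_{\varepsilon\to0}\Big(\sup_{[t_0,t_1]}\mathcal R+\int_{t_0}^{t_1}\|\nabla\tilde u\|^2+\|F\|^2\Big)\lesssim\ell^{3/4}.
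$$
Recall that $\|\nabla u\|\lesssim\|\nabla\tilde u\|+\|Z\|$, and let $\ell\to0$. We find that $\mathcal R\to0$ uniformly on $[t_0,t_1]$, and that $\nabla u\to0$ and $F\to0$ in $L^2(\Omega\times(t_0,t_1))$. Starting from $t_0=0$, finitely many such steps cover $[0,T]$. The theorem follows from (2.8) and $F=m\nabla\mu-m_0\nabla\bar\mu+ZB$. ∎
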